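# Semiprojectivity, K-nuclearity and duality for C\*-algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every separable K-nuclear C\*-algebra is shown to be KK-equivalent to a Kirchberg algebra, and every separable C\*-algebra having a Spanier–Whitehead dual to a semiprojective one. The method is to alter the connecting maps of a shape system within their homotopy classes. It follows that E-theory is not rigid. We also show that the equivariant form of Blackadar's inductive limit problem has a negative answer, and that equivariant E-theory need not be compactly generated.

## 1. Introduction

Semiprojective C\*-algebras were introduced in [EK] and [B1] to play the part of absolute neighborhood retracts in noncommutative shape theory. The principal simple examples are Kirchberg algebras, that is, simple separable nuclear purely infinite C\*-algebras. Blackadar conjectured in [B3] that a Kirchberg algebra satisfying the universal coefficient theorem (UCT) is semiprojective exactly when its K-theory is finitely generated. Following work of Szymański ([Sz]), Spielberg proved this when $K_1$ is torsion-free ([Sp]). Enders completed the proof, showing that any Kirchberg algebra $D$ is semiprojective if and only if $KK(D,\cdot)$ is continuous ([En]).

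Two general questions remain. The first is how much of bivariant K-theory these algebras account for, once nuclearity and the UCT are dropped. An algebra that is KK-equivalent to a nuclear one is K-nuclear in the sense of Skandalis ([Sk]). As far as we know, the converse has been open since that notion was introduced. We prove it in Theorem 2.4: *every separable K-nuclear C\*-algebra is KK-equivalent to a Kirchberg algebra.*

In the absence of the UCT, a natural substitute for finite generation of K-theory is the existence of a Spanier–Whitehead dual ([KS]). We prove in Theorem 3.3 that *every separable C\*-algebra having a dual is equivalent to a semiprojective Kirchberg algebra.* The same argument shows that E-theory is not rigid (Theorem 3.4), which answers a question of Bunke and Duenzinger ([BD]).

The second question is Blackadar's: is every separable C\*-algebra an inductive limit of semiprojective ones ([B1], [STW, Problem LXXXVIII])? Thiel obtained many positive results in [T]. We show that *the answer is negative for actions of* $\mathbb T^2$. The counterexamples are $C(\mathbb T^2)$ with the translation action, and $\mathcal O_2\otimes\mathcal O_2$ with the gauge action (Theorem 4.1). A stable form of the argument shows that equivariant E-theory for $Sp_4(\mathbb Z)$ is not compactly generated (Theorem 4.3). Such a failure was expected in [BD].

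We do not settle Blackadar's question without a group action. Nor do we know whether every semiprojective Kirchberg algebra has a dual; with the UCT it does ([KS]).

Section 2 combines the generalized inductive limits of Blackadar and Kirchberg ([BK]) with the shape-theoretic methods of Dadarlat and Thiel ([D], [T]). The example used in Section 3 is due to Skandalis. Section 4 uses Rieffel's deformation ([Ri]). Homotopies of group cocycles were studied in K-theory in [ELPW], and were played against property (T) in [ISW].

All C\*-algebras are separable, apart from multiplier algebras and algebras built from bounded functions. Unless stated otherwise, $\otimes$ is the maximal tensor product. We put $S=C_0(0,1)$, write $\mathcal K$ for the compact operators, and abbreviate "completely positive and contractive" to *cpc*.

**Definition.** A $*$-homomorphism $\gamma:C\to B$ is *semiprojective* if the following holds. Let $J_1\subseteq J_2\subseteq\cdots$ be ideals of a C\*-algebra $D$, and let $\sigma:B\to D/\overline{\bigcup J_n}$ be a $*$-homomorphism. Then $\sigma\gamma$ lifts to some $D/J_n$. An algebra is semiprojective if its identity map is. A *shape system* for $B$ is an inductive sequence with limit $B$ and semiprojective connecting maps.

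A composition with a semiprojective factor is semiprojective.

**Remarks 1.1.** We use the following facts from shape theory.

(i) Every $B$ has a shape system with surjective connecting maps ([B1, 4.3]).

(ii) Let $\gamma:C\to B$ be semiprojective and $D=\varinjlim D_n$. For any $\sigma:B\to D$, the map $\sigma\gamma$ factors up to homotopy through some $D_n$. If $\sigma_0,\sigma_1:B\to D_n$ become homotopic in $D$, then $\sigma_0\gamma$ and $\sigma_1\gamma$ become homotopic in some $D_m$ ([B1, 3.1, 3.2]).

(iii) If two shape systems have the same algebras and homotopic connecting maps, their limits are shape equivalent. Shape equivalent algebras are isomorphic in the homotopy category of asymptotic morphisms, and so are E-equivalent ([D, 3.9]).

An asymptotic morphism $(\phi_t):C\to B$ is the same as a $*$-homomorphism from $C$ to
$$\mathfrak AB=C_b([0,\infty),B)/C_0([0,\infty),B).$$
A homotopy is an asymptotic morphism into $B[0,1]$. For stable $C$ and $B$, the group $E(C,B)$ consists of the homotopy classes of asymptotic morphisms $SC\to SB$. See [B2, §25].

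**Remarks 1.2.** We also use the following.

(i) Every homotopy invariant, stable, half-exact functor factors through E-theory. If $KK(A,\cdot)$ is half-exact, in particular if $A$ is K-nuclear, then $KK(A,\cdot)\to E(A,\cdot)$ is an isomorphism ([Sk], [B2, §25.6]).

(ii) Every nuclear C\*-algebra is KK-equivalent to a unital Kirchberg algebra (Kirchberg; see [R, 8.4.5]).

(iii) A C\*-algebra $L$ is nuclear if, for every finite set $X$ of contractions in $L$ and every $\varepsilon>0$, there are a finite-dimensional C\*-algebra $F$ and a cpc map $\rho:F\to L$ such that each element of $X$ is within $\varepsilon$ of the image of the unit ball of $F$ (Ozawa and Sato; see [Sa, Theorem 5.1]).

## 2. K-nuclearity

In this section we give a criterion for a C\*-algebra to have the shape of a nuclear one, and apply it to K-nuclear algebras.

We say that a cpc map $\rho:F\to B$ *$\varepsilon$-covers* a finite set $X\subseteq B$ if each element of $X$ is at distance less than $\varepsilon$ from the image of the unit ball of $F$.

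**Definition.** An asymptotic morphism $(\phi_t):C\to B$ is *approximately nuclear* if the following holds for every finite set $X$ of contractions in $C$ and every $\varepsilon>0$. For all large $t$, the set $\phi_t(X)$ is $\varepsilon$-covered by a cpc map from a finite-dimensional C\*-algebra.

It is enough to cover by a nuclear cpc map with arbitrary domain. Approximate nuclearity is preserved by composition with $*$-homomorphisms on either side.

**Theorem 2.1.** *Let $B=\varinjlim C_k$. Suppose that each map $C_k\to B$ is homotopic, as an asymptotic morphism, to an approximately nuclear one. Then $B$ is shape equivalent to a nuclear C\*-algebra.*

Fix a shape system $(B_n)$ for $B$ with surjective connecting maps $\gamma_n^m:B_n\to B_m$ and canonical maps $\pi_n:B_n\to B$. By Remark 1.1(ii), each $\pi_n$ factors up to homotopy through some $C_k$. Hence it too is homotopic to an approximately nuclear asymptotic morphism. The next lemma moves this property to the connecting maps.

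**Lemma 2.2.** *Let $X$ be a finite set of contractions in $B_n$, and let $\varepsilon>0$. There are $m>n$ and a semiprojective $*$-homomorphism $\beta:B_n\to B_m$ such that*

*(i) $\beta$ is homotopic to $\gamma_n^m$;*

*(ii) $\beta(X)$ is $\varepsilon$-covered by a cpc map from a finite-dimensional C\*-algebra into $B_m$.*

*Proof.* Let $\Phi:B_{n+3}\to\mathfrak A(B[0,1])$ be a homotopy from $\pi_{n+3}$ to an approximately nuclear asymptotic morphism. The algebra $\mathfrak A(B[0,1])$ is the limit of the successive quotients $C_b([k,\infty),B[0,1])$. Therefore $\Phi\gamma_{n+2}^{n+3}$ lifts to a continuous path of $*$-homomorphisms
$$\Phi_t:B_{n+2}\to B[0,1],\qquad t\ge k.$$
As $t\to\infty$, $\mathrm{ev}_0\Phi_t$ converges pointwise to $\pi_{n+2}$. So $\mathrm{ev}_0\Phi_t$ is homotopic to $\pi_{n+2}$ through $*$-homomorphisms, and hence so is $\mathrm{ev}_1\Phi_t$.

Fix $t$ large and put $\sigma=\mathrm{ev}_1\Phi_t$. Then $\sigma\gamma_n^{n+2}(X)$ is $\varepsilon$-covered by a cpc map $\rho:F\to B$ with $F$ finite-dimensional.

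By semiprojectivity, $\sigma\gamma_{n+1}^{n+2}$ lifts to a $*$-homomorphism $\sigma':B_{n+1}\to B_m$, for some $m>n+1$. The maps $\sigma'$ and $\gamma_{n+1}^m$ become homotopic in $B$. By Remark 1.1(ii) we may increase $m$ so that $\beta=\sigma'\gamma_n^{n+1}$ is homotopic to $\gamma_n^m$. The map $\beta$ is semiprojective because $\gamma_n^{n+1}$ is.

Finally, lift $\rho$ to a cpc map $F\to B_m$, by the Choi–Effros theorem. Condition (ii) consists of finitely many strict norm inequalities, and these hold in $B$. So they hold after a further increase of $m$. ∎

*Proof of Theorem 2.1.* We construct integers $1=n_1<n_2<\cdots$ and maps $\beta_k:B_{n_k}\to B_{n_{k+1}}$. Once $n_k$ is chosen, fix a dense sequence $(x_{k,i})_i$ in the unit ball of $B_{n_k}$. Let $X_k$ be the set of images in $B_{n_k}$, under the maps already constructed, of the elements $x_{j,i}$ with $i,j\le k$. Lemma 2.2, applied to $X_k$ and $1/k$, provides $n_{k+1}$ and $\beta_k$.

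Put $L=\varinjlim(B_{n_k},\beta_k)$. The images of the sets $X_k$ in $L$ increase, and their union is dense in the unit ball. The $k$th of them is $(1/k)$-covered by a cpc map from a finite-dimensional algebra. Thus $L$ is nuclear, by Remark 1.2(iii). It is shape equivalent to $B$, by Remark 1.1(iii). ∎

A $*$-homomorphism $\phi:A\to M(J)$ is *weakly nuclear* if $a\mapsto y^*\phi(a)y$ is nuclear for every $y\in J$. The algebra $A$ is *K-nuclear* if $1_A\in KK(A,A)$ is represented by a Kasparov module whose left action is weakly nuclear ([Sk]). Equivalently, $1_A$ is represented by a Cuntz pair of weakly nuclear $*$-homomorphisms (see [DE, §3]). This property is invariant under KK-equivalence.

**Lemma 2.3.** *If $A$ is stable and K-nuclear, then $\mathrm{id}_{SA}$ is homotopic to an approximately nuclear asymptotic morphism.*

*Proof.* Let $\phi_0,\phi_1:A\to M(A)$ be a weakly nuclear Cuntz pair representing $1_A$. Define a cpc map $s:A\to C([0,1],M(A))$ by
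$$s(a)(r)=(1-r)\phi_0(a)+r\phi_1(a).$$
It is multiplicative modulo $SA$. The resulting extension of $A$ by $SA$ represents $\pm1_A$ in $KK^1(A,SA)=KK(A,A)$.

Let $(u_t)$ be a continuous quasi-central approximate unit for this extension. The Connes–Higson asymptotic morphism $\phi:SA\to SA$ of the extension is asymptotic to $g\otimes a\mapsto g(u_t)s(a)$, and it represents $\pm1_A$ in $E(A,A)$ ([B2, §25.5]). A reflection of the suspension coordinate corrects the sign. So it remains to show that $\phi$ is approximately nuclear.

First note that $a\mapsto y^*s(a)y$ is nuclear for each $y\in SA$. Indeed, a partition of unity in the variable $r$ approximates this map by finite sums of maps $a\mapsto h\otimes b^*\phi_i(a)b$, with $h\in S_+$ and $b\in A$.

Now let $X\subseteq C_0((0,1),A)$ be a finite set of contractions, and let $\varepsilon>0$. Choose $g_1,\dots,g_m\in S_+$ with $\sum g_j\le1$, and points $r_j\in(0,1)$, such that
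$$\Bigl\|x-\sum_j g_j\otimes x(r_j)\Bigr\|<\varepsilon,\qquad x\in X.\tag{$*$}$$
Define $\rho_t:A^{\oplus m}\to SA$ by
$$\rho_t(a_1,\dots,a_m)=\sum_j g_j(u_t)^{1/2}\,s(a_j)\,g_j(u_t)^{1/2}.$$
This map is cpc and nuclear. For large $t$ and all $x\in X$, the element $\phi_t(x)$ is within $\varepsilon$ of $\rho_t(x(r_1),\dots,x(r_m))$. ∎

**Theorem 2.4.** *A separable C\*-algebra is K-nuclear if and only if it is KK-equivalent to a Kirchberg algebra.*

*Proof.* The condition is sufficient by [Sk]. Conversely, let $A$ be K-nuclear. We may assume that $A$ is stable. By Lemma 2.3, Theorem 2.1 applies to the constant sequence $SA$. Thus $SA$ is E-equivalent to a nuclear algebra $L$.

By Bott periodicity and Remark 1.2(ii), $A$ is E-equivalent to $SL$, and hence to a Kirchberg algebra $D$. By Remark 1.2(i), KK-theory and E-theory agree when the first variable is $A$ or $D$. Therefore the equivalence and its inverse lift to mutually inverse KK-classes. ∎

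## 3. Duality

We call $Q$ a *dual* of $A$ if there are morphisms $\eta:\mathbb C\to Q\otimes A$ and $\epsilon:A\otimes Q\to\mathbb C$ with
$$(\epsilon\otimes1_A)(1_A\otimes\eta)=1_A,\qquad(1_Q\otimes\epsilon)(\eta\otimes1_Q)=1_Q.$$
This makes sense in E-theory, and in KK-theory with either the maximal or the minimal tensor product.

More generally, $f\in E(C,A)$ is *of trace class* if there are an algebra $Q$, and classes $\eta\in E(\mathbb C,Q\otimes A)$ and $\epsilon\in E(C\otimes Q,\mathbb C)$, such that
$$f=(\epsilon\otimes1_A)(1_C\otimes\eta).$$

**Theorem 3.1.** *Let $A=\varinjlim A_k$, and suppose that the maps $A_k\to A$ are of trace class. Then $A$ is E-equivalent to a Kirchberg algebra.*

The point is that $\eta$ can be held fixed while $\epsilon$ runs through a nuclear algebra. An asymptotic morphism representing $\epsilon$ need not be completely positive. This is why we use the one-sided criterion of Remark 1.2(iii).

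**Lemma 3.2.** *Let $f:C\to A$ be a $*$-homomorphism of stable C\*-algebras, and suppose that it is of trace class. Then $S^2f$ is homotopic to an approximately nuclear asymptotic morphism.*

*Proof.* Represent $\eta$ by a $*$-homomorphism $h:S\to Q'\otimes A$, where $Q'=SQ$. Put $C'=SC$ and $N=S^2\otimes\mathcal K$. Represent the suspension of $\epsilon$ by a $*$-homomorphism $\Psi:C'\otimes Q'\to\mathfrak AN$. Let $\phi$ be the composition
$$C'\otimes S\xrightarrow{\ \mathrm{id}\otimes h\ }C'\otimes Q'\otimes A\xrightarrow{\ \Psi\otimes\mathrm{id}\ }\mathfrak A(N\otimes A).$$
Up to a reflection and the identification $\mathcal K\otimes A\cong A$, the map $\phi$ is homotopic to $S^2f$. We show that it is approximately nuclear.

Let $X\subseteq C_0((0,1),C')$ be a finite set of contractions, and let $\varepsilon>0$. Choose $g_j$ and $r_j$ as in $(*)$, and put $y_j=h(g_j)^{1/2}$. Then $\sum y_j^2\le1$. Using approximate units, choose positive contractions $e\in C'$ and $q\in Q'$ such that
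$$\Bigl\|(\mathrm{id}\otimes h)(x)-\sum_j(e\otimes y_j)\bigl(x(r_j)\otimes q\otimes1\bigr)(e\otimes y_j)\Bigr\|<\varepsilon,\qquad x\in X.$$

The elements $(\Psi\otimes\mathrm{id})(e\otimes y_j)$ form a contractive column. Lift it to functions $z_j(t)\in N\otimes A$ with $\sum z_j(t)^*z_j(t)\le1$. Define a cpc map $\rho_t:N^{\oplus m}\to N\otimes A$ by
$$\rho_t(n_1,\dots,n_m)=\sum_j z_j(t)^*(n_j\otimes1)z_j(t).$$
It is nuclear because its domain is.

Let $n_{x,j}(t)$ be a contractive lift of $\Psi(x(r_j)\otimes q)$. Applying $\Psi\otimes\mathrm{id}$ to the inequality above gives
$$\limsup_{t\to\infty}\bigl\|\phi_t(x)-\rho_t\bigl(n_{x,1}(t),\dots,n_{x,m}(t)\bigr)\bigr\|<\varepsilon,\qquad x\in X.\qquad∎$$

*Proof of Theorem 3.1.* Tensoring with $\mathcal K$, we may assume that all the algebras are stable. By Lemma 3.2, Theorem 2.1 applies to $S^2A=\varinjlim S^2A_k$. Now use Bott periodicity and Remark 1.2(ii). ∎

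**Theorem 3.3.** *Let $A$ be a separable C\*-algebra.*

*(i) If $A$ has a dual in E-theory, then $A$ is E-equivalent to a semiprojective Kirchberg algebra.*

*(ii) If $A$ has a dual in KK-theory, for either tensor product, then $A$ is KK-equivalent to a semiprojective Kirchberg algebra.*

*Proof.* Let $Q$ be the dual.

(i) The identity of $A$ is of trace class. By Theorem 3.1, $A$ is E-equivalent to a Kirchberg algebra $D$. There are natural isomorphisms
$$KK(D,B)\cong E(A,B)\cong K_0(Q\otimes B).$$
The last functor commutes with inductive limits. So $D$ is semiprojective, by Enders' theorem ([En]).

(ii) For the maximal tensor product, $KK(A,\cdot)\cong K_0(Q\otimes\cdot)$ is half-exact. Also $Q$ is a dual of $A$ in E-theory. By Remark 1.2(i), the equivalence obtained in (i) is a KK-equivalence.

For the minimal tensor product, represent $\eta$ on the graded module $\ell^2\otimes(Q\otimes_{\min}A)$, with the scalars acting unitally. Represent $\epsilon$ by a nondegenerate representation of $A\otimes_{\min}Q$ on a graded Hilbert space $H$, and let $\sigma$ be the corresponding representation of $A$. The Kasparov product $(\epsilon\otimes1_A)(1_A\otimes\eta)=1_A$ is then carried by $\ell^2\otimes H\otimes A$, with left action $1\otimes\sigma\otimes1$.

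Compressing by finite-rank projections on $\ell^2\otimes H$ shows that this action is weakly nuclear. So $A$ is K-nuclear, and by symmetry so is $Q$. By Theorem 2.4 we may replace both by Kirchberg algebras. The two tensor products then agree, and the previous case applies. ∎

Bunke and Duenzinger proved that E-theory is a compactly assembled stable $\infty$-category, and asked whether it is rigid ([BD]). In a rigid category every compact morphism is of trace class (see [Ra]). They also proved that a semiprojective $*$-homomorphism into an algebra of the form $S^2D\otimes\mathcal K$ is a compact morphism.

**Theorem 3.4.** *There are a C\*-algebra $D$ and a semiprojective $*$-homomorphism into $S^2D\otimes\mathcal K$ that is not of trace class. Consequently E-theory is not rigid.*

*Proof.* We follow [Sk]. Let $\Gamma$ be a cocompact lattice in $Sp(2,1)$, and let $D=C_r^*(\Gamma)$. Then $\Gamma$ has property (T) and $D$ is exact. Moreover, the representation of $D\otimes D$ on $\ell^2(\Gamma)$ by left and right translations factors through $D\otimes_{\min}D$ modulo the compact operators ([Sk], [BO, Chapter 5]).

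For any $A$, let $I(A)$ be the kernel of $A\otimes D\to A\otimes_{\min}D$. Both tensor products are exact in $A$, so $I$ is exact. Thus $K_0(I(\cdot))$ factors through E-theory. It vanishes on nuclear algebras.

Let $p\in D\otimes D$ be the image of the Kazhdan projection under $g\mapsto\lambda_g\otimes\lambda_g$. Then $p\in I(D)$, since $\lambda\otimes\lambda$ has no invariant vectors. The representation on $\ell^2(\Gamma)$ carries $I(D)$ into the compact operators, and the image of $p$ fixes $\delta_e$. Hence $K_0(I(D))\neq0$, and $D$ is not E-equivalent to a nuclear algebra.

Now take a shape system for $S^2D\otimes\mathcal K$. By Theorem 3.1, its canonical maps cannot all be of trace class. ∎

## 4. Group actions

Equivariant semiprojectivity is defined as in Section 1, with invariant ideals and equivariant maps ([P], [PST]).

**Theorem 4.1.** *Neither of the following $\mathbb T^2$-algebras is an equivariant inductive limit of equivariantly semiprojective ones:*

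*(i) $C(X)$, where $\mathbb T^2$ acts freely on a nonempty compact metrizable space $X$;*

*(ii) $\mathcal O_2\otimes\mathcal O_2$, with the product of the gauge actions.*

For a $\mathbb T^2$-algebra $P$, let $P_m$ ($m\in\mathbb Z^2$) denote the spectral subspaces. Put
$$\omega_\theta(m,n)=e^{i\theta(m_1n_2-m_2n_1)/2}.$$
Semiprojectivity gives a small deformation of $P$ within itself, and this can be repeated as often as we like.

**Lemma 4.2.** *Let $P$ be equivariantly semiprojective. There are linear contractions $T_\theta:P_m\to P_m$, for $0\le\theta\le\pi$ and $m\in\mathbb Z^2$, pointwise continuous in $\theta$, such that $T_0=\mathrm{id}$ and*
$$T_\theta(x^*)=T_\theta(x)^*,\qquad T_\theta(xy)=\omega_\theta(m,n)\,T_\theta(x)T_\theta(y),\qquad x\in P_m,\ y\in P_n.$$

*Proof.* For $0\le\delta\le1$, let $H_\delta$ be the universal C\*-algebra generated by a central copy of $C[0,\delta]$, with variable $\theta$, and unitaries $w_m$ satisfying $w_mw_n=\omega_\theta(m,n)w_{m+n}$. Let $\mathbb T^2$ act on $H_\delta$ so that $w_m$ has degree $-m$.

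Let $D_\delta$ be the fixed-point algebra of $P\otimes H_\delta$, equipped with the action coming from $P$. Its spectral subspaces are $C([0,\delta],P_m)w_m$. The restriction maps $D_1\to D_\delta$ are surjective, and their limit as $\delta\to0$ is $D_0$. Moreover $x\mapsto xw_m$ identifies $P$ equivariantly with $D_0$.

This identification lifts to an equivariant $*$-homomorphism $P\to D_\delta$ for some $\delta>0$. It sends $x\in P_m$ to $f_xw_m$, say. The maps $R_\theta(x)=f_x(\theta)$ have the required properties for $0\le\theta\le\delta$. Choose $k\ge\pi/\delta$, and let $T_\theta=(R_{\theta/k})^k$. ∎

In particular, $T_\theta$ is a $*$-homomorphism on $P_0$. For $a\in P_{(1,0)}$ and $b\in P_{(0,1)}$ we have
$$\|e^{i\theta}T_\theta(a)T_\theta(b)-T_\theta(b)T_\theta(a)\|\le\|ab-ba\|.\tag{$**$}$$

*Proof of Theorem 4.1.* Let $A$ be either algebra, and suppose that it is such a limit. By averaging, homogeneous elements of $A$ are approximated by homogeneous elements from the terms of the sequence. Let $\kappa:P\to A$ be the map from a sufficiently late term. There is a projection $e\in P_0$ with $\kappa(e)=1$. By continuity, $\kappa T_\theta(e)=1$ for all $\theta$.

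*Case (i).* Since the action is free, there are $r$ functions of degree $(1,0)$ whose squared moduli sum to $1$, and likewise $r$ of degree $(0,1)$. So we may assume that there are $a_1,\dots,a_r\in P_{(1,0)}$ and $b_1,\dots,b_r\in P_{(0,1)}$ with
$$\Bigl\|\sum a_i^*a_i-e\Bigr\|<\tfrac12,\qquad\Bigl\|\sum b_j^*b_j-e\Bigr\|<\tfrac12,\qquad\|a_ib_j-b_ja_i\|<\tfrac1r.$$
Let $\chi$ be $\kappa$ followed by a point evaluation. Then $|\chi T_\pi(a_i)|^2>1/(2r)$ for some $i$, and $|\chi T_\pi(b_j)|^2>1/(2r)$ for some $j$. For this pair, the left side of $(**)$ at $\theta=\pi$ exceeds $1/r$. This is a contradiction.

*Case (ii).* Let $s_1,s_2$ and $t_1,t_2$ be the commuting Cuntz families generating $A$. Using polar decomposition, we may assume that $ePe$ contains Cuntz families $a_1,a_2$ and $b_1,b_2$, of degrees $(1,0)$ and $(0,1)$, with $\|a_ib_j-b_ja_i\|<1/8$.

There are continuous paths of unitaries $x_\theta,y_\theta$ in the UHF algebra $A_0$ such that
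$$\kappa T_\theta(a_i)=x_\theta s_i,\qquad\kappa T_\theta(b_j)=y_\theta t_j.$$
The endomorphisms $\lambda(z)=\sum s_izs_i^*$ and $\mu(z)=\sum t_jzt_j^*$ of $A_0$ preserve its unique tracial state $\tau$. Put
$$W_\theta=\sum_{i,j}(x_\theta s_iy_\theta t_j)(y_\theta t_jx_\theta s_i)^*=x_\theta\,\lambda(y_\theta)\,\mu(x_\theta)^*\,y_\theta^*.$$

The de la Harpe–Skandalis determinant associated with $\tau$ is additive for pointwise products of paths ([HS]). So it vanishes on $(W_\theta)_{0\le\theta\le\pi}$.

On the other hand, $(**)$ gives $\|e^{i\theta}W_\theta-1\|<1/2$. Thus $W_\theta=e^{-i\theta}e^{ih_\theta}$ for a continuous self-adjoint path with $\|h_\theta\|<1$. The determinant is therefore $(-\pi+\tau(h_\pi)-\tau(h_0))/2\pi$, which is not zero. ∎

Equivariant semiprojectivity passes to closed subgroups of compact groups ([PST, Theorem 3.11]). So case (i) holds for every compact Lie group of rank at least two.

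We finish with a stable version. Let $G$ be a countable group, and let $E^G$ be equivariant E-theory. The functor from $G$-algebras to $E^G$ preserves inductive limits ([BD]). So if $X$ is a compact object, then $E^G(X,\cdot)$ is continuous. The category is *compactly generated* if every object is a countable filtered colimit of compact ones.

**Theorem 4.3.** *Suppose that $G$ has a central extension $\widetilde G$ by $\mathbb Z$ with property (T). Then $E^G$ is not compactly generated.*

The hypothesis holds for $G=Sp_4(\mathbb Z)$, taking for $\widetilde G$ its inverse image in the universal cover of $Sp_4(\mathbb R)$ ([BHV, §1.7]).

Let $c$ be a normalized integer cocycle for the extension. Define projective representations on $\ell^2(G)$ by
$$\lambda_s(g)\delta_h=e^{isc(g,h)}\delta_{gh}.$$
The unitary $\delta_h\otimes\xi\mapsto\delta_h\otimes\lambda_s(h)\xi$ depends strongly continuously on $s$, and gives
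$$\lambda_t\otimes\lambda_s\cong\lambda_{t+s}\otimes1.\tag{$\dagger$}$$

For a strongly continuous family $(\pi_s)$ of projective representations and an interval $J$, let $K(J,\pi_s)$ be $C_0(J,\mathcal K)$ with the fibrewise action $\operatorname{Ad}\pi_s$. Put $N=K([0,\pi),\lambda_s)$.

**Lemma 4.4.** *If $X$ is compact in $E^G$, then $X\otimes N\cong0$.*

*Proof.* The algebra $\mathcal K_0=(\mathcal K,\operatorname{Ad}\lambda_0)$ is $E^G$-equivalent to $\mathbb C$. It is the limit of $K([0,\delta],\lambda_{\pm s})$ as $\delta\to0$. So for some $\delta=\pi/k$, the equivalence $X\to X\otimes\mathcal K_0$ lifts to morphisms
$$a_\pm:X\to X\otimes K([0,\delta],\lambda_{\pm s}).$$

Fix $t$, and put $J=[0,\delta)$ and $N_t=K(J,\lambda_{t+s})$. Applying $a_-$ and then $a_+$, each followed by the fibrewise tensor product, gives morphisms
$$X\otimes N_t\longrightarrow X\otimes K(J,\lambda_{-s}\otimes\lambda_{t+s})\longrightarrow X\otimes K(J,\lambda_s\otimes\lambda_{-s}\otimes\lambda_{t+s}).$$
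Their composition is induced in the same way by a morphism
$$b:X\to X\otimes K([0,\delta],\lambda_s\otimes\lambda_{-s}),$$
whose evaluation $b_0$ at $0$ is an equivalence.

By $(\dagger)$, the field $K([0,\delta],\lambda_s\otimes\lambda_{-s})$ is equivariantly trivial. Since the interval is contractible, $b$ equals $b_0$ followed by the inclusion of constant sections. Thus the composition above is identified with $b_0\otimes1_{N_t}$, and is an equivalence.

Again by $(\dagger)$, the middle algebra is an equivariant cone, and so is zero in $E^G$. Hence $X\otimes N_t\cong0$. Finally, $N$ has a finite composition series with subquotients $N_{j\delta}$, $0\le j<k$. ∎

*Proof of Theorem 4.3.* The functor $X\mapsto K_*((X\otimes N)\rtimes_{\max}G)$ is a homology theory on $E^G$ that preserves countable sums. By Lemma 4.4 it vanishes on compact objects, and hence on their countable filtered colimits. It suffices to show that it does not vanish on $\mathbb C$.

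Let $U_g$ be the canonical unitary multipliers of $N\rtimes_{\max}G$. Put $w_g=\lambda_s(g)^*U_g$, where $s$ is regarded as a central multiplier. The $w_g$ commute with $N$ and satisfy $w_gw_h=e^{-isc(g,h)}w_{gh}$. So they define a representation of $\widetilde G$ in which the central generator acts as $e^{-is}$.

Let $p$ be the image of the Kazhdan projection of $\widetilde G$. It commutes with $N$, and $e^{-is}p=p$. Hence $f(s)p=f(0)p$ for every $f\in C[0,\pi]$. Choose $f\in C_0[0,\pi)$ with $f(0)=1$, and a rank-one projection $e\in\mathcal K$. Then $q=(f\otimes e)p$ is a projection in $N\rtimes_{\max}G$.

The covariant pair $(\mathrm{ev}_0,\lambda_0)$ maps $N\rtimes_{\max}G$ onto $\mathcal K$. It sends each $w_g$ to $1$, and therefore sends $q$ to $e$. Thus $[q]\neq0$ in $K_0(N\rtimes_{\max}G)$. ∎
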